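\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\sym}{{\rm sym}\,}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Hessian estimates for hyperk\"ahler metrics and the structure of non-collapsed limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a non-collapsed Gromov-Hausdorff limit of hyperk\"ahler manifolds. The aim of this paper is to describe the metric of $X$ near each of its singular points. Cheeger and Tian \cite{CT2} conjectured that non-collapsed limits of compact manifolds with special holonomy, subject to a bound on a characteristic number, are orbifolds outside a set of codimension $6$. Tian \cite[Section 1]{T} conjectured that the singular set is stratified by smooth manifolds, and that along the top stratum the limit is locally a product with a cone $\bR^{4}/\Gamma$. We prove both conjectures in the hyperk\"ahler case. We also show that $X$ is locally bi-Lipschitz equivalent to its tangent cone at every point, with distortion decaying at a polynomial rate. The main tool is a bound for the second derivatives of harmonic functions which does not involve the curvature.

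Earlier work on these questions goes through complex geometry. Donaldson and Sun \cite{DS} showed that polarised K\"ahler-Einstein limits are normal varieties with unique tangent cones, and the recent preprint \cite{HF} treats the complex structure of limits without a polarisation. Orbifold regularity of singular K\"ahler-Einstein metrics on compact varieties was studied by Li and Tian \cite{LT} and by Guenancia and P\u{a}un \cite{GP}. Kaledin \cite{K} stratified symplectic singularities, and Namikawa and Odaka \cite{NO}, \cite{O} identify their germs holomorphically with cones. For compact limits it should be possible to reach Corollary 1 below by combining results of this kind. But they do not describe the metric at the deeper singular points. There, convergence to the cone was proved by Hein and Sun \cite{HS} for a class of isolated singularities, and by Chiu and Sz\'ekelyhidi \cite{CS} more generally at the level of K\"ahler potentials. Our arguments are Riemannian and use none of these results.

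We work under the following hypotheses.

\begin{itemize}
\item $(M,g)$ is a complete hyperk\"ahler manifold of real dimension $m=4n$, with complex structures $I_{1},I_{2},I_{3}$ and K\"ahler forms $\omega_{\nu}=g(I_{\nu}\,\cdot,\cdot)$.
\item There is a base point $p$ with $\Vol\, B(p,1)\geq v>0$.
\item $X$ is a pointed Gromov-Hausdorff limit of a sequence $M_{i}$ of such manifolds, with $n,v$ fixed.
\end{itemize}

We only consider points within a fixed distance of $p$. (Other points are covered by changing $p$ and $v$.) So Bishop-Gromov comparison gives $\Vol\,B(x,r)\geq C^{-1}r^{m}$ for $r\leq 1$, and there are uniform Sobolev, Poincar\'e, Morrey and mean value inequalities for functions. Constants depend only on $n$ and $v$ unless we say otherwise.

For $x\in X$ let $k(x)$ be the largest $k$ such that some tangent cone at $x$ splits off $\bR^{k}$, and put $X_{k}=\{x:k(x)=k\}$.

\begin{thm}
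\begin{enumerate}
\item Each $x\in X$ has a unique tangent cone $C_{x}$. There is a homeomorphism from a neighbourhood of $x$ to a neighbourhood of the vertex of $C_{x}$ which takes $x$ to the vertex, preserves the function $k$, and changes distances in $B(x,r)$ by a factor $1+O(r^{\alpha})$, where $\alpha>0$.
\item $X_{k}$ is empty unless $4$ divides $k$. With its induced length metric, $X_{k}$ is a smooth hyperk\"ahler manifold of dimension $k$.
\item If $C_{x}=\bR^{m}/\Gamma$ for a finite group $\Gamma$, then $X$ is a smooth hyperk\"ahler orbifold near $x$.
\end{enumerate}
\end{thm}

At a point of $X_{m-4}$ the tangent cone is the product of $\bR^{m-4}$ with the cone over a smooth Einstein $3$-manifold, so the third item applies. Hence we have

\begin{cor}
$X$ is a smooth hyperk\"ahler orbifold outside a closed set of Hausdorff codimension at least $8$.
\end{cor}

The number $8$ is sharp, as one sees by scaling down the Calabi metric on $T^{*}\bC{\bf P}^{2}$.

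\

Theorem 1 rests on two estimates on the smooth manifold $M$. With the centre $x$ understood, write
$$ \Vert T\Vert_{q,r}=\Big(r^{-m}\int_{B(x,r)}\vert T\vert^{q}\Big)^{1/q},\qquad \Vert T\Vert_{r}=\Vert T\Vert_{2,r}. $$

\begin{thm}
If $\sigma$ is an exact, coclosed $2$-form on $B(x,r)\subset M$, with $r\leq 1$, then $\vert\sigma(x)\vert\leq C\Vert\sigma\Vert_{r}$.
\end{thm}

Exactness is essential: the inequality fails for the $L^{2}$ harmonic form on a small Eguchi-Hanson space.

We identify vector fields with $1$-forms, and endomorphisms with bilinear forms. For a symmetric endomorphism $h$ put $P_{\nu}(h)=I_{\nu}h+hI_{\nu}$. The quaternion relations give
\begin{equation}\label{alg} 2I_{3}h=P_{3}(h)+I_{1}P_{2}(h)-P_{1}(h)I_{2}. \end{equation}
If $\Delta u$ is constant then $I_{\nu}\nabla u$ is harmonic and divergence-free, since $M$ is Ricci-flat. So $P_{\nu}(\nabla^{2}u)=d(I_{\nu}\nabla u)$ is exact and coclosed. From (\ref{alg}) and the Bochner formula we get

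\begin{cor}
If $\Delta u$ is constant on $B(x,r)$, with $r\leq 1$, then
$$\vert\nabla^{2}u(x)\vert\leq C\Vert\nabla^{2}u\Vert_{r/2}\leq Cr^{-1}\Vert\nabla u\Vert_{r}.$$
\end{cor}

Theorem 2 is in turn a consequence of a rigidity property of cones. Define
$$ E(x,r)=\min\Big(1,\ \inf_{\rho}\big(\Vert\nabla^{2}\rho-g\Vert_{r}+r^{-1}\vert\nabla\rho(x)\vert\big)\Big),\qquad \mu(x,r)=\sum_{\nu}\inf_{\beta}\Vert\omega_{\nu}-d\beta\Vert_{r}. $$
Here $\rho$ runs over solutions of $\Delta\rho=m$ on $B(x,r)$, and $\beta$ over smooth $1$-forms on this ball. Thus $E$ measures how far the ball is from being a cone about $x$, and $\mu$ measures the size of the K\"ahler classes.

\begin{thm}
There are $L,C$ and $\alpha>0$ such that for each $x$ we can find numbers $1=s_{0}\geq s_{1}\geq\dots\geq s_{L}=0$ with the following property. If $s_{l+1}<r\leq s_{l}$ then
$$ \mu(x,r)\leq C\,\frac{s_{l+1}}{r},\qquad E(x,r)\leq C\left(\Big(\frac{s_{l+1}}{r}\Big)^{\alpha}+\Big(\frac{r}{s_{l}}\Big)^{\alpha}\right). $$
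\end{thm}

The starting point for both estimates is a theorem of Chiu \cite{Ch} on harmonic $1$-forms, recalled in Section 3. Combined with (\ref{alg}) it bounds second derivatives in every $L^{q}$ with $q<\infty$. That is not enough to control the flow of a vector field, and our task is to reach $q=\infty$.

\section{Theorems 2 and 3 imply Theorem 1}

We use the following standard facts, from \cite{A}, \cite{CC1}, \cite{CC2} except where indicated.
\begin{itemize}
\item Volumes of balls converge, and tangent cones are metric cones.
\item The regular set $\cR=X_{m}$ is open, and the convergence there is smooth. We can suppose that the $I_{\nu}$ converge too.
\item Any two points of $\cR$ are joined by a minimising geodesic in $\cR$ \cite{CoN}.
\item Let $r_{y}$ be the largest $r\leq 1$ such that $\vert\Riem\vert\leq r^{-2}$ on $B(y,r)$. Then \cite{CN}
\begin{equation}\label{cn} \Vol\{y\in B(x,1):r_{y}<s\}\leq Cs^{3}. \end{equation}
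In particular the singular set has zero capacity.
\item If a ball is close to a ball in a product $\bR^{l}\times Z$, then a smaller concentric ball carries an $\epsilon$-splitting map, and conversely. This is a harmonic map to $\bR^{l}$ with bounded gradient, whose Gram matrix $\langle\nabla u_{a},\nabla u_{b}\rangle$ is close to the identity in the mean and whose Hessian is small in the scale-invariant $L^{2}$ norm.
\end{itemize}
Tangent cones of $X$ are limit spaces of the same kind, so all that we prove applies to them too.

We also need a remark about $\mu$. Suppose that $\Delta\rho=m$ on $B(x,r)\subset M$ and put $h=\nabla^{2}\rho-g$. The form $P_{\nu}(h)=d(I_{\nu}\nabla\rho)-2\omega_{\nu}$ is closed and coclosed. On a smooth domain lying between $B(x,r/2)$ and $B(x,3r/4)$, let $\eta_{\nu}$ be the representative of its cohomology class with least $L^{2}$ norm. Then
\begin{equation}\label{hodge} P_{\nu}(h)=\eta_{\nu}+\tau_{\nu},\qquad \Vert\eta_{\nu}\Vert_{r/2}\leq C\mu(x,r),\qquad \Vert\tau_{\nu}\Vert_{r/2}\leq C\Vert h\Vert_{r}, \end{equation}
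where $\tau_{\nu}$ is exact and coclosed.

\begin{lem}
There is a $\delta>0$ such that if some ball $B(y,r)\subset X$, with $r\leq 1$, is within pointed Gromov-Hausdorff distance $\delta r$ of a ball in a product $\bR^{l}\times Z$, then every tangent cone at $y$ splits off $\bR^{l}$.
\end{lem}

To see this, take $y_{i}\rightarrow y$ and $\epsilon$-splitting maps on balls $B(y_{i},r')\subset M_{i}$. By Corollary 2 their Hessians are bounded by $C/r'$ on $B(y_{i},r'/2)$, so their Gram matrices are uniformly Lipschitz. If $\epsilon$ is small these matrices are therefore close to the identity at $y_{i}$ itself. Make them equal to the identity there by a linear change. On $B(y_{i},s)$ we then have an $O(s/r')$-splitting map, and we let $s$ tend to $0$.

\

Thus all tangent cones at $y$ have Euclidean factor of dimension exactly $k(y)$. Also $k$ is preserved by any local homeomorphism between limit spaces whose bi-Lipschitz constant is close enough to $1$. Suppose that $Y_{i}$ are vector fields on corresponding regions of $M_{i}$, with $\vert Y_{i}\vert$ and $\vert\nabla Y_{i}\vert$ bounded. Their flows for time $t$ distort small distances by at most $e^{C\vert t\vert}$. So a subsequence converges to a local flow on $X$, and {\it this flow preserves each $X_{k}$}.

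\

We now prove the first item of Theorem 1. For the rest of this section constants may depend on $x$. Choose $x_{i}\rightarrow x$ and pass to a subsequence along which the numbers $s_{l}$ of Theorem 3 converge. Using the first interval whose lower end tends to zero we find that, for all small $r$,
$$ \limsup_{i} E(x_{i},r)\leq Cr^{\alpha},\qquad \lim_{i}\mu(x_{i},r)=0. $$
Put $r_{j}=2^{-j}$. For each large $j$, and $i$ large depending on $j$, choose a solution of $\Delta\rho_{j}=m$ on $B(x_{i},64r_{j})$ with $\rho_{j}(x_{i})=0$ and
$$\Vert\nabla^{2}\rho_{j}-g\Vert_{64r_{j}}+r_{j}^{-1}\vert\nabla\rho_{j}(x_{i})\vert\leq Cr_{j}^{\alpha}.$$
By Corollary 2 we have, on $B(x_{i},8r_{j})$,
\begin{equation}\label{diff} \vert\nabla^{2}\rho_{j}\vert\leq C,\qquad \vert\nabla^{l}(\rho_{j}-\rho_{j+1})\vert\leq Cr_{j}^{2-l+\alpha}\quad(l=0,1,2). \end{equation}
In the decomposition (\ref{hodge}) for $\rho_{j}$, the forms $\eta_{\nu}$ tend to zero in $L^{2}$ as $i\rightarrow\infty$, while $\vert\tau_{\nu}\vert\leq Cr_{j}^{\alpha}$ on $B(x_{i},16r_{j})$ by Theorem 2. Pass to limits on $X$, keeping the same notation. By (\ref{alg}) we get $\vert\nabla^{2}\rho_{j}-g\vert\leq Cr_{j}^{\alpha}$ at all regular points of $B(x,16r_{j})$. Integrating along geodesics in $\cR$ which start arbitrarily near $x$, we obtain on $B(x,8r_{j})$
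$$ \rho_{j}=r^{2}/2+O(r_{j}^{2+\alpha}),\qquad \vert\nabla\rho_{j}\vert=r+O(r_{j}^{1+\alpha}), $$
where $r$ now denotes the distance from $x$.

Let $\chi$ be a cut-off function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large $j_{0}$ put
$$ \rho=\rho_{j_{0}}+\sum_{j\geq j_{0}}\chi(\rho_{j}/r_{j}^{2})\,(\rho_{j+1}-\rho_{j}). $$
At distance $r$ from $x$ this is one of the $\rho_{j}$ plus a bounded number of terms of the sum, all with $r_{j}$ comparable to $r$. So (\ref{diff}) gives, on $\cR$,
\begin{equation}\label{rho} \nabla^{2}\rho=g+O(r^{\alpha}),\qquad \rho=\frac{r^{2}}{2}(1+O(r^{\alpha})),\qquad \vert\nabla\rho\vert^{2}=2\rho\,(1+O(r^{\alpha})). \end{equation}
On each annulus about $x$, $\rho$ is a limit of functions on $M_{i}$ with bounded Hessian. Hence $-\nabla\rho$ generates a flow $\Psi_{t}$ on a punctured neighbourhood of $x$ which preserves $\cR$. We extend it by fixing $x$.

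By (\ref{rho}) the flow exists for all $t\geq 0$, and $\rho\circ\Psi_{t}=e^{-2t}\rho\,(1+O(r^{\alpha}))$ uniformly in $t$. Flowing backwards as well, we see that for small $r$ the set $\Psi_{t}(B(x,r))$ lies between the balls of radii $e^{-t}r/2$ and $2e^{-t}r$. The metrics $g_{t}=e^{2t}\Psi_{t}^{*}g$ on $\cR$ satisfy
$$ \frac{\partial g_{t}}{\partial t}=-2e^{2t}\Psi_{t}^{*}(\nabla^{2}\rho-g)=O(e^{-\alpha t}r^{\alpha})\,g_{t}. $$
Distances are computed by paths in $\cR$. So on a small ball about $x$ the functions $d_{t}(y,y')=e^{t}d(\Psi_{t}y,\Psi_{t}y')$ converge uniformly to a metric $d_{\infty}$, with $d_{\infty}/d=1+O(r^{\alpha})$ on $B(x,r)$. With the metric $d_{t}$ this small ball is isometric to a subset of $(X,e^{t}d)$ containing a ball of fixed radius about $x$. Hence a $d_{\infty}$-ball about $x$ is isometric to the ball about the vertex in every tangent cone. A cone is determined by any such ball, so the tangent cone is unique, and we have the required homeomorphism. It preserves $k$ near $x$ by Lemma 1.

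\

We turn to the second item. Let $x\in X_{k}$ and write $C_{x}=\bR^{k}\times C'$. Away from $\bR^{k}\times\{{\rm vertex}\}$ the tangent cones of $C_{x}$ split off a further line. So the first item shows that $X_{k}$ is a manifold, locally bi-Lipschitz equivalent to $\bR^{k}$.

As in Lemma 1, take harmonic functions $u_{1},\dots,u_{k}$ near $x_{i}$, vanishing at $x_{i}$, whose Gram matrix $G$ is uniformly invertible. Let $\cY$ be the collection of fields $\nabla u_{a}$, $I_{\nu}\nabla u_{a}$. They are harmonic and divergence-free, and are bounded together with their first derivatives. If $f$ is the inner product of two members of $\cY$, then $\nabla f$ and $\Delta f$ are bounded. For $Y\in\cY$ we have
$$ \Delta(Yf)=\dv\big((\Delta f)Y+2\nabla_{\nabla f}Y\big), $$
and the right hand side is the divergence of a bounded field. By the De Giorgi-Moser estimate $Yf$ is uniformly H\"older continuous. So we can suppose that all the functions $u_{a},f,Yf$ converge uniformly to functions on $X$. Among the $f$ are $G^{ab}$ and the Poisson brackets $\pi_{\nu}^{ab}=\langle I_{\nu}\nabla u_{a},\nabla u_{b}\rangle$.

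Blow up at a point $y\in X_{k}$ near $x$. The fields in $\cY$ converge to parallel fields on the regular part of $C_{y}$. Let $\xi=r\partial_{r}$ be the Euler field of the cone. A non-zero parallel field $Y$ is the gradient of the harmonic function $\langle Y,\xi\rangle$, which splits off a line, so $Y$ is tangent to the Euclidean factor. This factor is therefore spanned by the $\nabla u_{a}$ and preserved by the $I_{\nu}$ (compare \cite{CT2}). Thus $4$ divides $k$, and the matrices $G(y),\pi_{\nu}(y)$ are dual to the metric and K\"ahler forms of a quaternionic Hermitian structure on $\bR^{k}$. The blow-up of $X_{k}$ is the Euclidean factor, so also
\begin{equation}\label{len} d(y,y')=(1+o(1))\,\vert u(y')-u(y)\vert_{G(y)^{-1}}\qquad\mbox{as $y'\rightarrow y$ in $X_{k}$}. \end{equation}

For small $z\in\bR^{k}$, flow from $x$ for unit time along $\sum z_{a}(G^{-1})_{ab}\nabla u_{b}$. This gives a Lipschitz map into $X_{k}$ which is a right inverse to $u$. By invariance of domain, $u$ is a bi-Lipschitz chart on $X_{k}$. By (\ref{len}) the induced length metric is the Riemannian metric $G^{-1}$.

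In this chart the flow of $Y\in\cY$ is the flow of the Lipschitz field $\sum\langle Y,\nabla u_{a}\rangle\partial_{a}$. These fields span, and the derivative of $f$ along each is the H\"older function $Yf$. So $G$ and $\pi_{\nu}$ are of class $C^{1,\gamma}$ for some $\gamma>0$. The Jacobi identity $\sum_{\rm cyclic}(I_{\nu}\nabla u_{a})\pi_{\nu}^{bc}=0$ passes to the limit, and says that the three K\"ahler forms on $X_{k}$ are closed. By Hitchin's lemma \cite[Lemma 6.8]{Hi} they are parallel. Then the metric is weakly Ricci-flat, and so smooth in harmonic coordinates. Two charts give the same structure, as one sees by including both sets of functions in $\cY$.

\

For the third item, suppose that $C_{x}=\bR^{m}/\Gamma$. The preimage $S\subset\bR^{m}$ of the singular set is a finite union of linear subspaces of codimension at least $4$. Let $d_{S}$ be the distance to $S$, and $B$ the unit ball. Rescale a small neighbourhood of $x$ and pull back its smooth structure and metric by the homeomorphism above. We get a Ricci-flat metric on $B\setminus S$ which is $(1+\epsilon)$-bi-Lipschitz to the Euclidean one, with $\epsilon$ as small as we please. Anderson's theorem \cite{A} gives $\vert\Riem\vert\leq\epsilon'd_{S}^{-2}$, where $\epsilon'\rightarrow 0$ with $\epsilon$. We have to remove the singularity. (See \cite{AS} for related results.)

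\begin{lem}
Let $f$ be a positive function on $B\setminus S$ with $f=O(d_{S}^{-a})$ for some $a<2$, and with $\Delta f\geq -Vf$, where $V\geq 0$. If $V\leq\epsilon''d_{S}^{-2}$, with $\epsilon''$ small depending on $a,q$ and $S$, then $f\in L^{q}_{\rm loc}(B)$. If $V\in L^{m}$, then $f$ is locally bounded and satisfies the mean value inequality.
\end{lem}

Choose $s>1$ with $as<2$. For $q\geq s$ and $K>0$ put $F=f^{s/2}\min(f,K)^{(q-s)/2}$. Multiplying the inequality by $\chi^{2}F^{2}/f$ and integrating gives
$$ \int\vert\nabla(\chi F)\vert^{2}\leq C(q,s)\int(\vert\nabla\chi\vert^{2}+V\chi^{2})F^{2} $$
for $\chi$ of compact support in $B\setminus S$. In the first case we absorb the term in $V$ by the Hardy inequality for each subspace in $S$. In the second we absorb it, up to a multiple of $\int\chi^{2}F^{2}$, by the Sobolev inequality. Cutting off at distance $t$ from $S$ costs $O(t^{2-as})$, so the resulting estimate holds for all $\chi$ of compact support in $B$. Letting $K\rightarrow\infty$ and iterating in the usual way, from $q=s$, proves the lemma.

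\

The refined Kato inequality of \cite{BKN} says that $\vert\nabla\Riem\vert^{2}\geq(1+c)\vert\nabla\vert\Riem\vert\vert^{2}$ for Ricci-flat metrics, with $c=c(m)\in(0,1)$. So Lemma 2 applies to $f=(1+\vert\Riem\vert^{2})^{(1-c)/2}$ with $V=C\vert\Riem\vert$. The first part gives $\Riem\in L^{m}_{\rm loc}$, and then the second shows that $\Riem$ is locally bounded. After rescaling again, $\vert\Riem\vert\leq 1$.

Let $w:B\rightarrow\bR^{m}$ be harmonic for our metric, with the boundary values of the identity map. Interior estimates give $\vert\nabla w\vert=O(d_{S}^{-1})$, so $\nabla w$ is locally bounded by Lemma 2. Then $\vert\nabla^{2}w\vert=O(d_{S}^{-1})$ and $\Delta\nabla^{2}w=\Riem*\nabla^{2}w$. So Lemma 2 and the Bochner formula bound $\nabla^{2}w$ on the half-sized ball, independently of $\epsilon$. Comparing energies, $dw$ is within $O(\epsilon)$ of the identity in $L^{2}$. Hence the Gram matrix of $w$, being Lipschitz, is uniformly close to the identity on this ball.

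Since the complement of $S$ in a ball is connected, the Jacobian has a fixed sign. So $w$ is quasiregular with dilatation close to $1$, and in dimension at least $3$ such a map is a local homeomorphism \cite{MRV}. In the harmonic coordinates $w$ the metric is Lipschitz and solves the Einstein equation outside a set of codimension $4$. It is therefore a weak solution everywhere, and so smooth. The parallel forms $\omega_{\nu}$ extend, and $\Gamma$ acts by isometries. This completes the proof of Theorem 1.

\section{Theorem 3 implies Theorem 2}

From now on we work on $M$. Theorem 3 is used only at the end of this section, so Lemma 3 and Propositions 1 and 2 will be available in its proof.

Chiu's theorem \cite[Theorem 1.4]{Ch} is the following. Suppose that $\vert{\rm Ric}\vert\leq 1$ on $B(y,2)$ and $\Vol\,B(y,1)\geq v$. Then for each $\gamma>0$, every harmonic $1$-form $\beta$ on $B(y,1)$ satisfies $\Vert d\beta\Vert_{s}\leq C(\gamma)s^{-\gamma}\Vert\beta\Vert_{1}$ for $s\leq 1/2$, the norms being centred at $y$.

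\begin{lem}
Let $q<\infty$ and $r\leq 1$. If $\beta$ is a harmonic $1$-form and $\Delta u$ is constant on $B(x,r)$, then
\begin{eqnarray}
\Vert d\beta\Vert_{q,r/2}&\leq& C(q)\,r^{-1}\Vert\beta\Vert_{r},\label{lq1}\\
r^{-1}\sup_{B(x,r/2)}\vert\nabla u\vert+\Vert\nabla^{2}u\Vert_{q,r/2}&\leq& C(q)\big(r^{-1}\vert\nabla u(x)\vert+\Vert\nabla^{2}u\Vert_{r}\big).\label{lq2}
\end{eqnarray}
\end{lem}

We can take $r=1$. Chiu's theorem and the elliptic estimate at the scale $r_{y}$ give $\vert d\beta(y)\vert\leq Cr_{y}^{-1/q}\Vert\beta\Vert_{1}$ on $B(x,1/2)$. So (\ref{lq1}) follows from (\ref{cn}). By (\ref{alg}) and the mean value inequality, the left hand side of (\ref{lq2}) is then at most $C\Vert f\Vert_{1}$, where $f=\vert\nabla u\vert$. Morrey's inequality with $q=2m$ shows that $f$ oscillates by at most $C\theta^{1/2}\Vert f\Vert_{1}$ on $B(x,\theta)$. With the Poincar\'e inequality this gives
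$$\Vert f\Vert_{1}\leq Cf(x)+C\theta^{1/2}\Vert f\Vert_{1}+C(\theta)\Vert\nabla^{2}u\Vert_{1},$$
and we take $\theta$ small.

\

Fix $\kappa=10^{-3}/m$ and let $\epsilon\leq\kappa$. By an {\it $\epsilon$-cone function at scale $r$} we mean a solution of $\Delta\rho=m$ on $B(x,10r)$ such that
$$ \Vert\nabla^{2}\rho-g\Vert_{5m,10r}\leq\epsilon,\qquad \big\vert\,\vert\nabla\rho\vert^{2}-2\rho\big\vert\leq\epsilon r^{2},\qquad \vert\rho-d(x,\cdot)^{2}/2\vert\leq\kappa r^{2}. $$
Let $\cV(r)$ be the ratio of $\Vol\,B(x,r)$ to the volume of the Euclidean $r$-ball. We call a scale $r\leq\delta$ {\it $\delta$-conical} if $\cV(\delta r)-\cV(r/\delta)\leq\delta$. Since $\cV$ is monotone, the remaining scales in $(0,1]$ are covered by $C(\delta)$ intervals of the form $[r,2r]$.

At a $\delta$-conical scale the almost cone theorem \cite{CC1} provides a solution of $\Delta\rho=m$ on $B(x,100r)$ with $\vert\nabla\rho\vert\leq Cr$, which we call a {\it standard} function. After scaling to $r=1$, $\rho-d(x,\cdot)^{2}/2$ tends to zero uniformly as $\delta\rightarrow 0$, while $h=\nabla^{2}\rho-g$ and $e=\vert\nabla\rho\vert^{2}-2\rho$ tend to zero in $L^{2}$. By Lemma 3 and interpolation, $h$ tends to zero in $L^{5m}$ on $B(x,50)$. Since $\nabla e=2h(\nabla\rho)$, Morrey's inequality shows that $e$ tends to zero uniformly on $B(x,10)$. So a standard function is an $\epsilon$-cone function, and $\nabla\rho(x)$ is small, once $\delta$ is small.

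In the next two propositions $\rho$ is an $\epsilon$-cone function at scale $1$, with $\epsilon$ small. For $1/100\leq t\leq 32$ the set $D_{t}=\{\rho<t\}$ is a smooth relatively compact domain, and $\vert\nabla\rho\vert$ is bounded above and below on its boundary. We call $t$ {\it good} if $\int_{\partial D_{t}}\vert h\vert^{5m}\leq\epsilon$. By the co-area formula the other values have measure at most $C\epsilon$.

\begin{prop}
Let $\sigma$ be an exact $2$-form on $B(x,10)$ and let $t$ be good. Then on $D_{t}$ we can write $\sigma=d\beta_{t}$, where $\beta_{t}$ is divergence-free, tangent to the boundary, and satisfies
$$\Vert\beta_{t}\Vert_{L^{2m/(m-2)}(D_{t})}\leq C\Vert\sigma\Vert_{L^{2}(D_{t})}.$$
If $\sigma$ is also coclosed, then $\beta_{t}$ is harmonic and $\Vert\sigma\Vert_{4,3}\leq C\Vert\sigma\Vert_{10}$.
\end{prop}

Write $D=D_{t}$. We obtain $\beta=\beta_{t}$ from any primitive by solving a Neumann problem. Since $\beta$ is divergence-free and $M$ is Ricci-flat,
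\begin{equation}\label{korn} \vert d\beta\vert^{2}=\vert\nabla\beta\vert^{2}-\dv(\nabla_{\beta}\beta)=2\vert\sym\nabla\beta\vert^{2}-2\,\dv(\nabla_{\beta}\beta). \end{equation}
Integrating the first identity gives
\begin{equation}\label{reilly} \int_{D}\vert\sigma\vert^{2}=\int_{D}\vert\nabla\beta\vert^{2}+\int_{\partial D}\frac{\vert\beta\vert^{2}+h(\beta,\beta)}{\vert\nabla\rho\vert}. \end{equation}
For any function $f$, the divergence theorem for $\vert f\vert\nabla\rho$ and for $f^{2}\nabla\rho$ gives
$$ \int_{\partial D}\vert f\vert\leq C\int_{D}(\vert\nabla f\vert+\vert f\vert),\qquad \int_{D}f^{2}\leq C\Big(\int_{D}\vert\nabla f\vert^{2}+\int_{\partial D}f^{2}\Big). $$
Apply the first of these to $\vert f\vert^{2(m-1)/(m-2)}$, and apply the $L^{1}$ Sobolev inequality of $M$ to the extension of this function by zero. We see that the $W^{1,2}(D)$ norm of $f$ controls its norms in $L^{2m/(m-2)}(D)$ and in $L^{2(m-1)/(m-2)}(\partial D)$. Now take $f=\vert\beta\vert$. As $t$ is good, $h$ is small in $L^{m-1}(\partial D)$, so the term involving $h$ in (\ref{reilly}) can be absorbed. This proves the estimate. For the last statement choose a good $t\geq 30$ and use (\ref{lq1}).

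\

Now define
$$ N(\sigma,\rho,s)=s^{-m-2}\int_{B(x,2s)}(s^{2}-\rho)_{+}\vert\sigma\vert^{2}. $$
The next result improves Price's monotonicity formula \cite{P} by four powers of the radius when the form is exact. It is related to the description of homogeneous harmonic $1$-forms on cones in \cite{CT1}, \cite{Ch}.

\begin{prop}
If $\sigma$ is exact and coclosed on $B(x,10)$ then
$$ N(\sigma,\rho,1)-N(\sigma,\rho,1/2)\geq\int\!\!\int_{D_{t}}(t-\rho)\vert\sym\nabla\beta_{t}\vert^{2}\,dt-C\epsilon\Vert\sigma\Vert_{10}^{2}, $$
where the outer integral is over the good $t$ in $[1/4,1]$.
\end{prop}

Normalise so that $\Vert\sigma\Vert_{10}=1$. Put $J(t)=\int_{D_{t}}(t-\rho)\vert\sigma\vert^{2}$, so that $J'(t)=\int_{D_{t}}\vert\sigma\vert^{2}$, and let $\zeta$ be the contraction of $\sigma$ with $\nabla\rho$. The tensor
\begin{equation}\label{stress} T_{ab}=\vert\sigma\vert^{2}g_{ab}-2\sigma_{ac}\sigma_{bc} \end{equation}
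is divergence-free, with trace $(m-4)\vert\sigma\vert^{2}$. Pairing it with the derivative of $(t-\rho)\nabla\rho$ gives
$$ (m-4)J+\int_{D_{t}}(t-\rho)\langle T,h\rangle=\int_{D_{t}}\big(\vert\nabla\rho\vert^{2}\vert\sigma\vert^{2}-2\vert\zeta\vert^{2}\big). $$
The term in $h$ is $O(\epsilon)$, by the $L^{4}$ bound of Proposition 1. Since $\vert\nabla\rho\vert^{2}=2t-2(t-\rho)+O(\epsilon)$ we obtain
\begin{equation}\label{price} 2tJ'=(m-2)J+2\int_{D_{t}}\vert\zeta\vert^{2}+O(\epsilon). \end{equation}

Let $t$ be good. Write $\beta=\beta_{t}$ and $Q=\int_{D_{t}}(t-\rho)\vert\sym\nabla\beta\vert^{2}$. We compute $J$ in two ways. Since $d^{*}((t-\rho)\sigma)=\zeta$ we have $J=\int_{D_{t}}\langle\beta,\zeta\rangle$. On the other hand
$$ \int_{D_{t}}(t-\rho)\,\dv(\nabla_{\beta}\beta)=\int_{D_{t}}\langle\nabla_{\beta}\beta,\nabla\rho\rangle=-\int_{D_{t}}\nabla^{2}\rho(\beta,\beta), $$
so (\ref{korn}) and Proposition 1 give $J=2Q+2\int_{D_{t}}\vert\beta\vert^{2}+O(\epsilon)$. Expanding $\int\vert\zeta-2\beta\vert^{2}\geq 0$ we get $\int_{D_{t}}\vert\zeta\vert^{2}\geq 2J+4Q-C\epsilon$. Hence
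$$ 2tJ'-(m+2)J\geq 8Q-C\epsilon. $$
For the other values of $t$ the left hand side is at least $-C$. The proposition follows by integrating the derivative of $t^{-(m+2)/2}J$ from $1/4$ to $1$.

\

We can now deduce Theorem 2. By scaling we take $r=1$. Put $r_{j}=2^{-j}$ and, for $j\geq 6$, $e_{j}=E(x,64r_{j})+r_{j}$. Theorem 3 gives $\sum e_{j}^{\gamma}\leq C(\gamma)$ for each $\gamma>0$. Fix a small $\delta$, and call $j$ {\it regular} if $e_{j}\leq\delta$ and $r_{j}$ is $\delta$-conical. All but a bounded number of indices are regular.

For regular $j$ choose $\rho_{j}$ on $B(x,64r_{j})$, vanishing at $x$, for which the quantity in the definition of $E$ is at most $e_{j}$. We claim that $\rho_{j}$ is a $Ce_{j}^{\gamma}$-cone function at scale $r_{j}$, for a fixed $\gamma\in(0,1)$. The first two conditions follow from Lemma 3, interpolation and Morrey's inequality, just as for standard functions. The third follows by applying (\ref{lq2}) to the difference between $\rho_{j}$ and a standard function. If $j+1$ is also regular, then (\ref{lq2}) gives
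$$\vert\rho_{j}-\rho_{j+1}\vert\leq C(e_{j}+e_{j+1})r_{j}^{2}\qquad\mbox{on } B(x,2r_{j}).$$
Put $N_{j}=N(\sigma,\rho_{j},r_{j})$. For such a pair of indices Proposition 2 now yields
$$ N_{j+1}\leq N_{j}+C(e_{j}^{\gamma}+e_{j+1}^{\gamma})\Vert\sigma\Vert_{r_{j-4}}^{2}. $$
For every regular $j$ we have $\Vert\sigma\Vert^{2}_{r_{j}}\leq 3N_{j}\leq C\Vert\sigma\Vert^{2}_{r_{j-1}}$. Let $A_{j}$ be the maximum of the numbers $\Vert\sigma\Vert_{r_{l}}^{2}$ for $0\leq l\leq j$ and $3N_{l}$ for regular $l\leq j$. Then $A_{j+1}\leq CA_{j}$ always, and
$$A_{j+1}\leq\big(1+C(e_{j}^{\gamma}+e_{j+1}^{\gamma})\big)A_{j}$$
with a bounded number of exceptions. So $A_{j}\leq C\Vert\sigma\Vert_{1}^{2}$ for all $j$, and Theorem 2 follows on letting $j\rightarrow\infty$.

\section{Proof of Theorem 3: Rigidity of cones}

We show first that the K\"ahler classes decay as the scale increases. Next we show that they are the only obstruction to improving $\rho$ on a smaller ball. Then we iterate. The point $x$ is fixed and we write $\mu(r)=\mu(x,r)$.

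\begin{prop}
If $\delta$ is small and $r$ is $\delta$-conical, then $\mu(2r)\leq\mu(r)/2$.
\end{prop}

Scale to $r=1$ and let $\rho$ be a standard $\epsilon$-cone function, with $h$ and $D_{t}$ as before. For a $2$-form $\eta$, write $\eta^{\perp}$ for its component orthogonal to ${\mathfrak{sp}}(n)$. The curvature operator takes values in ${\mathfrak{sp}}(n)$. So if $\eta$ is harmonic the Weitzenb\"ock formula gives $\nabla^{*}\nabla\eta^{\perp}=0$, and $\vert\eta^{\perp}\vert^{2}$ is subharmonic. Let $h^{0}$ be the component of $h$ commuting with all the $I_{\nu}$. Then $P_{1}(h)^{\perp}=2I_{1}h^{0}$, so the mean value inequality gives the pointwise bound $\vert h^{0}\vert\leq C\epsilon$ on $B(x,5)$.

Fix $\nu$ and $t\in[1/4,3]$. Let $\eta$ be the representative of $[\omega_{\nu}]$ on $D_{t}$ with least $L^{2}$ norm. It is closed and coclosed, and its contraction with the normal vanishes on the boundary. Put
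$$ H(t)=\int_{D_{t}}\vert\eta\vert^{2},\qquad W=\int_{\partial D_{t}}\vert\eta\vert^{2}\vert\nabla\rho\vert. $$
The form $\eta$ depends smoothly on $t$. Its derivative is exact, and so orthogonal to $\eta$. Therefore
\begin{equation}\label{had} H'(t)=\int_{\partial D_{t}}\frac{\vert\eta\vert^{2}}{\vert\nabla\rho\vert}\leq\frac{W}{2t-\epsilon}. \end{equation}
Let $T$ be the tensor (\ref{stress}) formed from $\eta$. The divergence theorem for $T(\nabla\rho)$ gives $W=(m-4)H+\int_{D_{t}}\langle T,h\rangle$. Now $h$ is trace-free, and the square of an element of ${\mathfrak{sp}}(n)$ commutes with the $I_{\nu}$. Hence
\begin{equation}\label{err} \vert\langle T,h\rangle\vert\leq C\big(\vert h^{0}\vert\,\vert\eta\vert^{2}+\vert h\vert\,\vert\eta\vert\,\vert\eta^{\perp}\vert\big). \end{equation}

We need a little more than an $L^{2}$ bound on $f=\vert\eta^{\perp}\vert$. For $1/100\leq s\leq t$, the derivative in $s$ of $\int_{\partial D_{s}}f^{2}\vert\nabla\rho\vert$ is
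$$\int_{D_{s}}\Delta f^{2}+m\int_{\partial D_{s}}f^{2}\vert\nabla\rho\vert^{-1}\geq 0.$$
So $\int_{\partial D_{s}}f^{2}\leq CW$. The mean value inequality on balls of radius comparable to $t-\rho$ gives $f^{2}\leq CW(t-\rho)^{1-m}$ where $\rho\geq 1/50$. By the maximum principle this holds on all of $D_{t}$. It follows that
$$ \int_{D_{t}}f^{2+1/m}\leq CW^{1/2m}\int_{D_{t}}(t-\rho)^{-1/2}f^{2}\leq CW^{1+1/2m}. $$
Since $h$ is $O(\epsilon)$ in $L^{5m}$, H\"older's inequality and (\ref{err}) give
$$W\leq(m-4+C\epsilon)H+C\epsilon\sqrt{HW}.$$
For small $\epsilon$ we deduce from (\ref{had}) that $2tH'\leq(m-3)H$. Take $t_{1}=1/2-2\kappa$ and $t_{2}=2+2\kappa$, so that $\overline{D}_{t_{1}}\subset B(x,1)$ and $B(x,2)\subset D_{t_{2}}$. Then
$$H(t_{2})\leq(t_{2}/t_{1})^{(m-3)/2}H(t_{1})\leq 2^{m-2}H(t_{1}),$$
which proves the proposition.

\begin{prop}
There are $\delta,\theta_{0}>0$ with the following property. Let $r$ be $\delta$-conical, let $\rho$ be any solution of $\Delta\rho=m$ on $B(x,r)$, and suppose that $h=\nabla^{2}\rho-g$ is in $L^{2}$. Then there are $\theta\in[\theta_{0},1/2]$ and a harmonic function $w$ on $B(x,\theta r)$ such that
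$$ \Vert h-\nabla^{2}w\Vert_{\theta r}\leq\frac{1}{4}\Vert h\Vert_{r}+C\mu(r),\qquad \vert\nabla w(x)\vert\leq r\Vert h\Vert_{r}. $$
\end{prop}

If $\mu(r)\geq\delta\Vert h\Vert_{r}$ we take $w=0$ and $\theta=1/2$. We claim that otherwise the conclusion holds without the term $C\mu(r)$. If this is false, there is a sequence of counterexamples with $\delta=\theta_{0}=1/i$. Scale to $r=1$. Divide $h$, and the forms $\eta_{\nu},\tau_{\nu}$ of (\ref{hodge}), by $\Vert h\Vert_{1}$. Then $\eta_{\nu}\rightarrow 0$ in $L^{2}$, and the $\tau_{\nu}$ are bounded in $L^{2}$.

For dyadic $s\leq 1/32$ put $N_{i}(s)=\sum_{\nu}N(\tau_{\nu},d(x,\cdot)^{2}/2,s)$. Pass to a subsequence so that these converge to limits $N_{\infty}(s)$. Proposition 2, applied with standard functions at scale $s$, shows that $N_{\infty}(s/2)\leq N_{\infty}(s)$. So $N_{\infty}(s)$ has a finite limit as $s\rightarrow 0$. We can therefore choose dyadic $s_{i}\rightarrow 0$ so slowly that
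\begin{itemize}
\item $is_{i}\rightarrow\infty$ and $\Vert\eta_{\nu}\Vert_{s_{i}}\rightarrow 0$;
\item $N_{i}(16s_{i})$ is bounded;
\item $N_{i}(s_{i})-N_{i}(s_{i}/2)\rightarrow 0$.
\end{itemize}
Rescale so that $s_{i}$ becomes $1$, keeping the pointwise norms of the tensors unchanged. A subsequence of the manifolds converges to a metric cone. By Proposition 2 there are good values $t_{i}\in[1/4,1]$ for which the primitives $\beta_{\nu}$ of $\tau_{\nu}$ satisfy $\Vert\sym\nabla\beta_{\nu}\Vert_{2/3}\rightarrow 0$. These primitives are harmonic and bounded in $L^{2}$. So on the regular part of the ball of radius $1/2$ in the cone they converge, along a subsequence, to bounded Killing fields $Y_{\nu}$.

The $\tau_{\nu}$ are bounded in $L^{4}$, so none of their $L^{2}$ norm is lost at the singular set. By (\ref{alg}), $h$ converges strongly in $L^{2}$ to the symmetric trace-free tensor
$$ h_{\infty}=-I_{3}\big(\nabla Y_{3}+I_{1}\nabla Y_{2}-(\nabla Y_{1})I_{2}\big). $$
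For a Killing field, the derivative of $\nabla Y_{1}$ in any direction is a curvature endomorphism, and this commutes with $I_{2}$. So $A=[\nabla Y_{1},I_{2}]$ is parallel. The Euler field $\xi$ has $\nabla\xi=1$, so
$$(\nabla Y_{1})I_{2}=\nabla(I_{2}Y_{1}+A\xi).$$
Hence $h_{\infty}=\nabla Z$ for a bounded field $Z$, which is closed and divergence-free. Integrating along rays from the vertex we get $Z=\nabla w_{\infty}$. The function $w_{\infty}$ is Lipschitz and harmonic on the regular set. It is weakly harmonic on the whole ball, since the singular set has zero capacity.

A harmonic function on a ball in the limit is, on any smaller ball and along a subsequence, a $W^{1,2}$ limit of harmonic functions on the approximating spaces \cite{AH}. Take such functions $w_{i}\rightarrow w_{\infty}$ on the balls of radius $1/4$. By Lemma 3 their Hessians are bounded in $L^{4}$ on the balls of radius $1/8$. So $\Vert h-\nabla^{2}w_{i}\Vert_{1/8}\rightarrow 0$, while $\nabla w_{i}(x)$ is bounded. Undoing the normalisations, the claim holds for large $i$ with $\theta=s_{i}/8$. This contradiction proves Proposition 4.

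\

To control $\nabla\rho(x)$ in the iteration we need some auxiliary functions. We define dyadic numbers $1=\lambda_{0}\geq\lambda_{1}\geq\dots\geq\lambda_{m}>0$ and harmonic functions $u_{l}$ on $B(x,\lambda_{l})$, for $1\leq l\leq m$, as follows. Given $u_{1},\dots,u_{k}$, call a function {\it $k$-reduced} if its gradient at $x$ is orthogonal to theirs. Let $\lambda_{k+1}$ be the largest dyadic $\lambda\leq\lambda_{k}$ for which $B(x,\lambda)$ carries a $k$-reduced harmonic function $u$ with
$$\vert\nabla u(x)\vert=1,\qquad \lambda\Vert\nabla^{2}u\Vert_{\lambda}\leq 1,$$
and let $u_{k+1}$ be such a function. This is possible because $M$ is smooth. Put $\lambda_{m+1}=0$. If $2\lambda_{k+1}\leq r\leq\lambda_{k}/2$, then by construction
\begin{equation}\label{red} \vert\nabla u(x)\vert\leq Cr\Vert\nabla^{2}u\Vert_{r} \end{equation}
for every $k$-reduced harmonic $u$ on $B(x,r)$. Also (\ref{lq2}) with $q=2m$ gives
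\begin{equation}\label{lin} r\Vert\nabla^{2}u_{l}\Vert_{r}\leq C(r/\lambda_{k})^{1/2}\qquad(l\leq k). \end{equation}

Fix $\delta$ as in Propositions 3 and 4, and a small constant $c>0$ to be chosen. We can divide $(0,1]$ into a bounded number of intervals $(a,b]$, each of one of two kinds:
\begin{itemize}
\item $b\leq 2a$;
\item every $r\in(a,b]$ is $\delta$-conical, and $2\lambda_{k+1}\leq a<b\leq c\lambda_{k}$ for some $k$.
\end{itemize}
The end points will be the numbers $s_{l}$ of Theorem 3. On an interval of the first kind there is nothing to prove, since $E$ and $\mu$ are bounded. On an interval of the second kind Proposition 3 gives $\mu(r)\leq Ca/r$. (If $a=0$ it gives $\mu=0$.) It remains to estimate $E$ there.

At each scale $r\in(a,b]$, take a standard function and subtract a combination of $u_{1},\dots,u_{k}$ to make it $k$-reduced. Call the result $\rho^{(r)}$. By (\ref{lin}) we have $\Vert\nabla^{2}\rho^{(r)}\Vert_{r}+r^{-1}\vert\nabla\rho^{(r)}(x)\vert\leq C$.

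Start with $r_{0}=b$ and $\rho_{0}=\rho^{(b)}$. Suppose that we have a $k$-reduced solution $\rho_{j}$ on $B(x,r_{j})$, with $r_{j}>a$, and put $h_{j}=\nabla^{2}\rho_{j}-g$. Take $\theta$ and $w$ from Proposition 4, and define
$$ r_{j+1}=\theta r_{j},\qquad \rho_{j+1}=\rho_{j}-w+\sum_{l\leq k}\langle\nabla w(x),\nabla u_{l}(x)\rangle\,u_{l}. $$
This is again $k$-reduced. By (\ref{lin}) the last term contributes at most $Cc^{1/2}\Vert h_{j}\Vert_{r_{j}}$ to $\Vert h_{j+1}\Vert_{r_{j+1}}$. So for a suitable $c$ we have
$$ \Vert h_{j+1}\Vert_{r_{j+1}}\leq\frac{1}{2}\Vert h_{j}\Vert_{r_{j}}+C\frac{a}{r_{j}},\qquad \vert\nabla\rho_{j+1}(x)-\nabla\rho_{j}(x)\vert\leq r_{j}\Vert h_{j}\Vert_{r_{j}}. $$
The first inequality gives $\Vert h_{j}\Vert_{r_{j}}\leq C(2^{-j}+a/r_{j})$. In particular these norms are bounded as long as $r_{j}>a$. So (\ref{red}), applied to $\rho_{j}-\rho^{(r_{j})}$, shows that $\vert\nabla\rho_{j}(x)\vert\leq Cr_{j}$. At the last index with $r_{j}>a$ this is at most $Ca$, and if $a=0$ it tends to zero. Summing the second inequality from that end we get
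$$ \vert\nabla\rho_{j}(x)\vert\leq Ca+C\sum_{l\geq j,\ r_{l}>a}(2^{-l}r_{l}+a)\leq Cr_{j}\big(2^{-j}+(a/r_{j})^{1/2}\big). $$
Finally choose $\alpha\in(0,1/2]$ with $\theta_{0}^{\alpha}\geq 1/2$. Since $r_{j}\geq\theta_{0}^{j}b$ we have $2^{-j}\leq(r_{j}/b)^{\alpha}$. This is the required bound on $E(x,r_{j})$. For $r_{j+1}<r<r_{j}$ we restrict $\rho_{j}$ to the smaller ball, and the proof of Theorem 3 is complete.

\section{Discussion}

\begin{enumerate}
\item The quaternions enter in two ways. The identity (\ref{alg}) recovers a symmetric tensor from $2$-forms. In (\ref{err}), the part of a harmonic form which can concentrate pairs only with the part of $h$ which is pointwise small. With a single complex structure the Hessian estimate is false. Indeed Corollary 2 implies, by scaling, that a harmonic function of linear growth on a hyperk\"ahler manifold with Euclidean volume growth has parallel gradient. But Li's Calabi-Yau metric on $\bC^{3}$ \cite{L} has Euclidean volume growth and carries a non-constant holomorphic function of linear growth with a critical point. We make no claim about the conjectures of \cite{CT2}, \cite{T} for the other holonomy groups.

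\item The exponent $\alpha$ comes from the compactness argument in Proposition 4, and we have no explicit value for it. At an orbifold point the true rate is $r^{2}$, and it would be interesting to know whether this holds at every point. The flows of Section 2 show that $C_{x}$ varies continuously, in the bi-Lipschitz sense, as $x$ moves in $X_{k}$. One expects that it is in fact locally constant, but we have not proved this.
\end{enumerate}

\end{document}
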